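\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\head}[1]{\medskip\noindent{\bf\boldmath #1}\ \nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hspace{.2cm}$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\St}{St}

\begin{document}

\title{\bf Cusps and rigidity of the moduli space\\ of cubic surfaces}
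\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be the orbifold fundamental group of the moduli space of smooth complex cubic surfaces, and let $\Gamma$ be its extension by complex conjugation. We prove that every quasi-isometry of $\Gamma$ lies at bounded distance from a left translation. It follows that $\Gamma$ is the abstract commensurator of $G$ and that $\Out(G)=\Z/2$. This answers two questions of Baldi, Farb, Javanpeykar and Stover.

Along the way we show that $\Gamma$ is the full automorphism group of a natural analogue of the curve graph, and that any coarsely embedded product of two groups of exponential growth in $\Gamma$ lies near a single coset of the cusp subgroup.
\end{abstract}

\section{Introduction}

The moduli space $\calM$ of smooth complex cubic surfaces resembles two classical kinds of space. Like a locally symmetric variety, it has an arithmetic uniformization: Allcock, Carlson and Toledo \cite{ACT1} identified it with the complement of a totally geodesic divisor in a quotient of the complex $4$-ball. Like the moduli space of curves, it has an incomplete metric of negative curvature, and its orbifold fundamental group $G$ is generated by twists and is not a lattice in a connected Lie group \cite{ACT2}. Here we show that $G$ is as rigid as a mapping class group.

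Complex conjugation induces an automorphism of $G$ of order two. Let $\Gamma=G\rtimes\Z/2$ be the resulting extension, equipped with a word metric.

\begin{theorem}\label{thm:main}
For each $K\ge1$ there is a $D$ such that every $(K,K)$-quasi-isometry of $\Gamma$ lies within distance $D$ of left multiplication by a unique element of $\Gamma$. Every finitely generated group quasi-isometric to $G$ has a homomorphism to $\Gamma$ with finite kernel and finite-index image.
\end{theorem}

Baldi, Farb, Javanpeykar and Stover \cite[\S1]{BFJS} ask whether $\Out(G)$ is the group of order two generated by complex conjugation, and whether $\Gamma$ is the abstract commensurator of $G$. Theorem~\ref{thm:main} settles both questions.

\begin{theorem}\label{thm:comm}
Every isomorphism between finite-index subgroups of $G$ is conjugation by a unique element of $\Gamma$. In particular, the abstract commensurator of $G$ and the group $\Aut(G)$ both equal $\Gamma$, and $\Out(G)=\Z/2$.
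\end{theorem}

The closest earlier result is the theorem of \cite{BFJS} that the kernel of the monodromy $G\to\mathrm{PU}(4,1)$ is characteristic, which is used there to show that $\calM$ has no nontrivial holomorphic automorphism. That kernel is normal in $\Gamma$, so Theorem~\ref{thm:comm} gives another proof that it is characteristic. For mapping class groups, the counterpart of Theorem~\ref{thm:comm} is due to Ivanov \cite{Iv} and Korkmaz \cite{Ko}. The counterpart of Theorem~\ref{thm:main} is due to Hamenst\"adt \cite{Ha} and Behrstock--Kleiner--Minsky--Mosher \cite{BKMM}.

\head{The nodal graph.}
Let $X$ be the metric completion of the orbifold universal cover of $\calM$. By a theorem of Allcock \cite{Al1}, it is a CAT$(-1)$ space. The points added in the completion represent nodal cubic surfaces, and they form a union of convex subsets which we call {\em hyperplanes}. The {\em nodal graph} $\calN$ has a vertex for each hyperplane and an edge for each pair of hyperplanes that meet. The same construction, applied to the Weil-Petersson completion of Teichm\"uller space, produces the curve graph.

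\begin{theorem}\label{thm:graph}
The natural map $\Gamma\to\Aut(\calN)$ is an isomorphism.
\end{theorem}

The link of a vertex of $\calN$ is a graph of curves on the six-times-punctured sphere. We apply Korkmaz's theorem to each link and then show that the resulting elements of $\Gamma$ can be made to agree.

\head{Products and cusps.}
To pass from a quasi-isometry to an automorphism of $\calN$, we first show that it permutes the cosets of the cusp subgroup $P<\Gamma$. This is also the first step in Schwartz's work on nonuniform rank one lattices \cite{Sc}. In our case $P$ has a finite-index subgroup $F\times F\times F\times\Z$ with $F$ free and nonabelian, and we use this product structure to recognize it.

\begin{theorem}\label{thm:products}
Let $A_1$ and $A_2$ be finitely generated groups of exponential growth, and let $\kappa\ge1$. There is a $D_0$ with the following property. If $f\colon A_1\times A_2\to\Gamma$ is $\kappa$-Lipschitz and its fibers have at most $\kappa$ elements, then the image of $f$ lies within distance $D_0$ of a left coset of $P$.
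\end{theorem}

The cyclic groups generated by twists are then recovered as intersections of two conjugates of $P$.

\head{Remark.}
Hagen and Sisto \cite{HS} use coarse embeddings of products of trees to distinguish hierarchically hyperbolic groups and their subgroups, and the survey \cite{Wr} lists $G$ among the examples of hierarchical hyperbolicity. We do not use that theory. Our proof of Theorem~\ref{thm:products} is a count in an electric metric in the sense of Farb \cite{Fa}. It rests on the principle, familiar from separation profiles \cite{BST}, that a product of two spaces of exponential growth has no small cuts.

\head{Plan of the paper.}
Section~\ref{sec:prelim} states the results we quote about moduli and describes the hyperplanes and cusps of $X$. Theorem~\ref{thm:graph} is proved in Section~\ref{sec:graph}. Section~\ref{sec:electric} establishes the estimates on the electric metric, and Section~\ref{sec:products} uses them to prove Theorem~\ref{thm:products}. Theorems~\ref{thm:main} and~\ref{thm:comm} are deduced in Section~\ref{sec:qi}. The last section poses some questions.

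\section{Preliminaries}\label{sec:prelim}

\subsection{Ball quotients}

Let $\calE=\Z[\omega]$, where $\omega=e^{2\pi i/3}$. For $1\le n\le4$ let $\calE^{n,1}$ be the free $\calE$-module with basis $e_0,\dots,e_n$ and Hermitian form
$$\ip{x,y}=-x_0\bar y_0+x_1\bar y_1+\dots+x_n\bar y_n.$$
We represent points of complex hyperbolic space $\B^n$ by vectors in $\C^{n,1}$ of norm $-1$, and use the metric $\cosh d(x,y)=|\ip{x,y}|$. Its curvature is at most $-1$. For a null vector $v$, the function $\log|\ip{x,v}|$ is a Busemann function.

A {\em root} is a vector $r\in\calE^{n,1}$ of norm $1$. Its {\em mirror} is $r^\perp\subset\B^n$, and $\sinh d(x,r^\perp)=|\ip{x,r}|$. The mirrors form a locally finite family, whose union we denote by $\calA_n$. Two distinct mirrors meet exactly when $|\ip{r,r'}|<1$, that is, when their roots are orthogonal.

Let $\Lambda_n$ be the group of isometries of $\B^n$ induced by linear and antilinear automorphisms of $\calE^{n,1}$, and let $\Lambda_n^+$ be its holomorphic subgroup. These are lattices in the isometry group of $\B^n$. For $n\ge2$ the orthogonal complement of a root is isometric to $\calE^{n-1,1}$, because an indefinite unimodular lattice over $\calE$ is determined by its signature \cite{Al2}. Thus $\Lambda_n^+$ is transitive on mirrors.

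Let $T_n$ be the universal cover of $\B^n-\calA_n$. Let $\Gamma_n$ and $G_n$ be the groups of all lifts to $T_n$ of elements of $\Lambda_n$ and $\Lambda_n^+$ respectively. A {\em meridian} is an element of $G_n$ represented by a small loop around a generic point of the divisor $\Lambda_n^+\backslash\calA_n$. We quote the following facts.

\begin{theorem}\label{thm:quoted}
\begin{enumerate}
\item {\rm\cite{ACT1}} The orbifold $\calM$ is isomorphic to $\Lambda_4^+\backslash(\B^4-\calA_4)$. The group $\Lambda_4^+$ is transitive on the null lines of $\calE^{4,1}$.
\item {\rm(\cite{Li,Lo}; see \cite[\S\S2--3]{BFJS})} The group $G_4$ is generated by seven meridians that satisfy the Artin relations of the affine $E_6$ diagram.
\item {\rm(\cite{DM,Th}; see \cite{ACT3})} The orbifold $\Lambda_3^+\backslash(\B^3-\calA_3)$ is the moduli space of six-element subsets of $\mathbb P^1$. This identifies $G_3$ with the mapping class group of the six-times-punctured sphere, and meridians with half-twists.
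\end{enumerate}
\end{theorem}

So $G=G_4$ and $\Gamma=\Gamma_4$. We omit the subscript when $n=4$.

Let $M$ be a mirror and $\pi_M\colon\B^n\to M$ the orthogonal projection. For $y\in M$, let $\eta(y)$ be the minimum of $1$ and the distance from $y$ to the mirrors disjoint from $M$. This is a positive $1$-Lipschitz function. The {\em tube} about $M$ is
$$U_M=\{x\in\B^n\mid d(x,M)<\eta(\pi_M(x))\}.$$

\begin{lem}\label{lem:width}
If $y\in M$ and $u\in\calE^{n,1}$ has norm $-1$, then $\sinh\eta(y)\ge e^{-d(y,u)}$.
\end{lem}

\head{Proof:}
Let $r$ be a root of $M$, and let $r'$ be a root of a mirror $M'$ disjoint from $M$. If $|\ip{r,r'}|>1$, then $\cosh d(M,M')=|\ip{r,r'}|\ge\sqrt3$, so $d(M,M')>1$. Otherwise we may multiply $r'$ by a unit so that $\ip{r,r'}=1$. Then $v=r-r'$ is a nonzero null vector, and $\ip{u,v}$ is a nonzero element of $\calE$. Hence
$$\sinh d(y,M')=|\ip{y,v}|\ge e^{-d(y,u)}|\ip{u,v}|\ge e^{-d(y,u)}.$$
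Since $\sinh1>1$, the lemma follows. \qed

Choose ball coordinates $z_i=x_i/x_0$ in which $M=\{z_1=0\}$, and put $\vartheta=\arg z_1$. A unit speed path in $\B^n$ is represented by vectors $x(s)$ with $\ip{x',x}=0$ and $\ip{x',x'}=1$. The Cauchy--Schwarz inequality in $x^\perp$ gives $|x_1'|^2\le|x_1|^2+1$ and $|x_0'|\le|x_0|$. Therefore
\begin{equation}\label{eq:angle}
|d\vartheta|\le1+\coth d(\cdot,M).
\end{equation}

\subsection{Hyperplanes and twists}

Let $X_n$ be the metric completion of $T_n$. The covering map extends to an equivariant $1$-Lipschitz map $p\colon X_n\to\B^n$. Since the mirrors cross orthogonally, Allcock's theorem applies.

\begin{theorem}[\cite{Al1,ACT2}]
The space $X_n$ is {\rm CAT}$(-1)$.
\end{theorem}

We refer to \cite{BH} for the basic properties of such spaces. Fix $\delta$ so that all triangles in $X_n$, including those with ideal vertices, are $\delta$-thin.

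Suppose $y\in\B^n$ lies on exactly $k$ mirrors, and let $W$ be an open ball centered at $y$ that misses all the others. In suitable ball coordinates centered at $y$, the $k$ mirrors are $z_1=0,\dots,z_k=0$. Winding numbers show that $\pi_1(W-\calA_n)=\Z^k$ injects into $\pi_1(\B^n-\calA_n)$. So each component of $p^{-1}(W)$ is obtained from $W$ by letting $\arg z_1,\dots,\arg z_k$ range over $\R$. We call such a component a {\em local model}. It is a metric ball whose center is its only point over $y$, and its intersection with $T_n$ is connected and dense.

A {\em hyperplane} is a component of the preimage of a mirror. The local model above meets exactly $k$ hyperplanes, all of which contain its center. From now on $n\ge2$, so that $G_n$ is transitive on hyperplanes.

\begin{lem}\label{lem:tube}
Let $H$ be a hyperplane over the mirror $M$, and let $U_H$ be the component of $p^{-1}(U_M)$ containing it.
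\begin{enumerate}
\item $H$ is a closed convex copy of $X_{n-1}$.
\item On $U_H$ we have $d(x,H)=d(p(x),M)$, and $\vartheta\circ p$ lifts to a continuous function $\theta_H\colon U_H-H\to\R$.
\item The complex reflection $z_1\mapsto e^{\pi i/3}z_1$ has a lift $t_H\in G_n$ that fixes $H$ pointwise and adds $\pi/3$ to $\theta_H$. We have $gt_Hg^{-1}=t_{gH}^{\pm1}$ for $g\in\Gamma_n$, and restriction to $H$ gives an exact sequence
$$1\to\ip{t_H}\to\Stab_{\Gamma_n}(H)\to\Gamma_{n-1}\to1.$$
\end{enumerate}
\end{lem}

\head{Proof:}
Identify the complement in $M$ of the other mirrors with $\B^{n-1}-\calA_{n-1}$. A mirror other than $M$ that meets $U_M$ is orthogonal to $M$, and so is a union of fibers of $\pi_M$. It follows that the map
$$(\pi_M,\vartheta)\colon\B^n-\calA_n\to(\B^{n-1}-\calA_{n-1})\times S^1$$
is well defined and restricts to a homotopy equivalence on $U_M-\calA_n$. Hence each component $V$ of the preimage of $U_M$ in $T_n$ is simply connected. It has coordinates $T_{n-1}\times(0,1)\times\R$, in which the last two are a rescaled radius and an angle.

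Letting the radius tend to zero defines a $1$-Lipschitz map $T_{n-1}\to X_n$. A lift of $\pi_M$ extends to a $1$-Lipschitz map $X_n\to X_{n-1}$ which is a left inverse to it. We obtain an isometric embedding $X_{n-1}\to p^{-1}(M)$, whose image is closed and convex. A small local model at a point of the image meets $T_n$ in a connected set, which therefore lies in $V$. So the image is also open in $p^{-1}(M)$, and it is a hyperplane. The same local argument shows that each hyperplane $H$ over $M$ arises from exactly one $V$, namely $U_H\cap T_n$. This proves (1).

Statement (2) is clear on $V$, where $\theta_H$ is the angle coordinate. It extends to $U_H$ by continuity in the local models.

Let $t_H$ be the lift that acts on $V$ by adding $\pi/3$ to the angle. The conjugation formula is immediate. If $r$ is a root of $M$, then $\calE^{n,1}=\calE r\oplus r^\perp$. So the stabilizer of $M$ in $\Lambda_n$ maps onto $\Lambda_{n-1}$, with kernel generated by the reflection of order six. The stabilizer of $H$ consists of all lifts of this group to $V$, which gives the exact sequence. \qed

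We call $t_H$ the {\em twist} about $H$. The twists are the positively oriented meridians.

\begin{lem}\label{lem:twists}
\begin{enumerate}
\item If exactly $k$ hyperplanes pass through $x\in X_n$, their twists generate a group $Z_x\cong\Z^k$. It contains every deck transformation fixing $x$, and it has finite index in the stabilizer of $x$.
\item If distinct hyperplanes $H_1,\dots,H_j$ have a common point and the integers $m_i$ are nonzero, then the fixed set of $\prod t_{H_i}^{m_i}$ is $\bigcap H_i$.
\item Let $H$ and $H'$ be hyperplanes and let $m\ne0$. The following are equivalent: $H$ meets $H'$; the twists $t_H$ and $t_{H'}$ commute; $t_H^mH'=H'$.
\end{enumerate}
\end{lem}

\head{Proof:}
In a local model, each twist adds $\pi/3$ to one of the angles. Since point stabilizers in $\Lambda_n$ are finite, this gives (1). It also shows that $\bigcap H_i$ is open and closed in the fixed set in (2). That fixed set is convex, hence connected, so (2) follows.

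If $H$ meets $H'$, their twists commute by (1). If the twists commute, then $t_H$ preserves the fixed set $H'$ of $t_{H'}$. If $t_H^m$ preserves $H'$, it fixes the nearest point of $H'$ to any point of $H$, and this nearest point lies in $H$ by (2). \qed

Let $\calN_n$ be the intersection graph of the hyperplanes of $X_n$, so that $\calN=\calN_4$. The {\em link} of a vertex $H$ is the full subgraph on its neighbors. Its {\em star} $\St(H)$ is the link together with $H$.

\begin{lem}\label{lem:link}
For $n=3,4$, the map $H'\mapsto H\cap H'$ is an isomorphism from the link of $H$ in $\calN_n$ to $\calN_{n-1}$. The twist $t_{H'}$ restricts on $H$ to the twist about $H\cap H'$.
\end{lem}

\head{Proof:}
The set $H\cap H'$ is convex, and the local models show that it is open and closed in the preimage in $H$ of a mirror of $\B^{n-1}$. So it is a hyperplane of $H\cong X_{n-1}$. The local models also show that each hyperplane of $H$ arises from a unique $H'$, and they give the statement about twists. Finally, suppose two neighbors $H'$ and $H''$ of $H$ meet at a point $x$. Both of their twists preserve $H$, so both fix the nearest point of $H$ to $x$. That point lies in $H\cap H'\cap H''$. \qed

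\subsection{Cusps}

Now let $n=4$. For a primitive null vector $v\in\calE^{4,1}$, let $O_v\subset\B^4$ be the open horoball $|\ip{x,v}|<1/2$. Decomposing vectors along $x$ and $x^\perp$ gives $|\ip{v,v'}|\le2|\ip{x,v}||\ip{x,v'}|$ for null vectors $v,v'$, and $|\ip{v,r}|\le|\ip{x,v}|$ when $x$ lies on the mirror of $r$. Hence distinct horoballs $O_v$ have disjoint closures, and a mirror meets $O_v$ only if its root is orthogonal to $v$. The group $\Lambda$ acts cocompactly on the complement of these horoballs.

A {\em cusp} is a component of some $p^{-1}(O_v)$. A point of $X$ is {\em thick} if it lies in no cusp. In particular, boundary points of cusps are thick. Fix a thick point $o\in T$ and a cusp $O_0$, and let $P$ be the stabilizer of $O_0$ in $\Gamma$. The group $\Gamma$ is transitive on cusps. For a cusp $O=gO_0$ we write $P_O=gP$ for its coset and $\Gamma_O=gPg^{-1}$ for its stabilizer.

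\begin{lem}\label{lem:cusp}
\begin{enumerate}
\item Each cusp $O$ is an open horoball $\{b_O<0\}$, where $b_O$ is a Busemann function on $X$. It meets infinitely many hyperplanes.
\item There is a $C_0$ such that every thick point lies within $C_0$ of $\Gamma o$, and every point of $\partial O$ lies within $C_0$ of $P_O\,o$.
\item $P$ has a finite-index subgroup isomorphic to $F\times F\times F\times\Z$, where $F$ is a nonabelian free group of finite rank.
\end{enumerate}
\end{lem}

\head{Proof:}
We may assume that $O$ lies over $O_v$ with $v=e_0+e_4$. The roots orthogonal to $v$ are the unit multiples of $e_i+av$, with $1\le i\le3$ and $a\in\calE$. The functions $w_i=\ip{x,e_i}/\ip{x,v}$ make $O_v$ a bundle of half-planes over $\C^3$. The mirrors that meet $O_v$ are the infinitely many level sets of the $w_i$ with values in $\calE$.

Put $b(x)=\log(2|\ip{x,v}|)$. The geodesic flow toward $v$ preserves the $w_i$, so it lifts to $O\cap T$. Its flow lines are geodesic rays in $X$, because $p$ is $1$-Lipschitz. The flow contracts the level sets of $b\circ p$ in $O\cap T$ exponentially, and these level sets are connected. So all the rays have the same endpoint, and a suitable Busemann function $b_O$ at that endpoint equals $b\circ p$ on $O$. As $p$ is $1$-Lipschitz, $b_O\ge b\circ p$ on all of $X$. The connected set $\{b_O<0\}$ thus contains $O$ and lies in $p^{-1}(O_v)$. This proves (1).

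Statement (2) follows from cocompactness in $\B^4$ and in the horospheres about $v$, since paths can be perturbed off the mirrors and then lifted.

For (3), note that $w\colon\B^4-\calA\to(\C-\calE)^3$ restricts to a homotopy equivalence on $O_v-\calA$. So $O\cap T$ is the universal cover of $O_v-\calA$. The unipotent elements of the stabilizer of $O_v$ in $\Lambda$ form a finite-index subgroup $N$, which is a lattice in the Heisenberg group. It acts on $\C^3$ by translations, with kernel its center $\Z$. The translations form a finite-index subgroup of $\calE^3$, so they include $(m\calE)^3$ for some $m\ge1$.

Let $P'<\Gamma_O$ be the finite-index subgroup lying over the elements of $N$ that translate by $(m\calE)^3$. Put $F=\pi_1((\C-\calE)/m\calE)$. The action on the universal cover of $(\C-\calE)^3$ gives a surjection $P'\to F^3$ with kernel $\Z$, and the map $P'\to F^3\times N$ is injective. In particular the kernel is central. Each factor $F$ lifts to $P'$, being free. Lifts of different factors commute, because Heisenberg translations in complex-orthogonal directions commute. Hence $P'\cong F^3\times\Z$. \qed

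We call the endpoint of these rays the {\em center} of $O$. Suppose $b_O(x),b_O(y)\le K$ and $z\in[x,y]$. Then $z$ lies within $\delta$ of the ray from $x$ or from $y$ to the center, so
$$b_O(z)\le K+2\delta-\min\{d(z,x),d(z,y)\}.$$
This has two consequences.
\begin{itemize}
\item[(H1)] If a geodesic segment with thick endpoints passes within $K$ of a thick point $z$, then it contains a thick point within $2K+2\delta$ of $z$.
\item[(H2)] A convex set disjoint from a cusp $O$ meets the $K$-neighborhood of $O$ in a set of diameter at most $2K+4\delta$.
\end{itemize}
For distinct cusps $O$ and $O'$, let $\ell(O,O')$ be the geodesic line joining their centers.

\begin{lem}\label{lem:pairs}
\begin{enumerate}
\item The group $\Gamma_O\cap\Gamma_{O'}$ fixes $\ell(O,O')$ pointwise. The twists about the hyperplanes containing this line generate a finite-index subgroup of it.
\item Let $j\in\{0,1,2\}$, and let $H_1,\dots,H_j$ be distinct hyperplanes with a common point. There are cusps $O\ne O'$ such that these are exactly the hyperplanes containing $\ell(O,O')$.
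\item There is a $K_0$ with the following property. For any cusps $O\ne O'$ there is a $q\in\Gamma$ such that $qo$ lies within $K_0$ of $[uo,u'o]$ for all $u\in P_O$ and $u'\in P_{O'}$.
\end{enumerate}
\end{lem}

\head{Proof:}
Write $\ell=\ell(O,O')$. An isometry that preserves both horoballs fixes $\ell$ pointwise. Take $x\in\ell$. By Lemma~\ref{lem:twists}, a finite-index subgroup of $\Gamma_O\cap\Gamma_{O'}$ lies in $Z_x$, and its elements involve only twists about hyperplanes containing $\ell$. Conversely, such a twist fixes points of $O$ and of $O'$, so it preserves both cusps. This proves (1).

In (2), the intersection of the $H_i$ is a copy of $X_{4-j}$ lying over a ball $\B^{4-j}$. Null lines of $\calE^{4-j,1}$ are dense in the boundary of this ball. So two of them are joined by a geodesic that lies in no further mirror. This geodesic meets $\calA_{4-j}$ in a discrete set, and we lift it to $X_{4-j}$ by continuing through a local model at each point of that set. The lift is a geodesic since $p$ is $1$-Lipschitz, and it joins the centers of two cusps.

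For (3), choose a thick point $z\in\ell$, and choose $q$ with $d(qo,z)\le C_0$. The point $z$ lies within $2\delta$ of $[uo,u'o]$, or of the ray from $uo$ to the center of $O$, or of the ray from $u'o$ to the center of $O'$. We have $b_O(z)\ge0$ and $b_O(uo)=b_{O_0}(o)$. So in the second case $d(z,uo)\le b_{O_0}(o)+4\delta$. The third case is symmetric. \qed

\section{Automorphisms of the nodal graph}\label{sec:graph}

This section contains the proof of Theorem~\ref{thm:graph}. We first treat the links.

\begin{lem}\label{lem:connected}
The graphs $\calN_3$ and $\calN_4$ are connected.
\end{lem}

\head{Proof:}
We argue as in \cite[Prop.~3.1]{BFJS}. By Theorem~\ref{thm:quoted}, $G_n$ is generated by twists whose commuting graph is connected: the five standard half-twists when $n=3$, and the seven meridians when $n=4$. By Lemma~\ref{lem:twists}(3), their hyperplanes lie in one component of $\calN_n$. Each generator fixes a vertex of this component, so $G_n$ preserves it. But $G_n$ is transitive on vertices. \qed

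\begin{lem}\label{lem:faithful}
For $n=2,3,4$, the action of $\Gamma_n$ on $\calN_n$ is faithful.
\end{lem}

\head{Proof:}
Suppose $g$ preserves every hyperplane. Its image in $\Lambda_n$ preserves the line through every root. The roots $e_1,\dots,e_n$ and $e_0+e_1+e_i$, for $i\ge2$, show that this image is the identity or complex conjugation. The root $e_0+\omega e_1+e_2$ rules out the latter. So $g$ is a deck transformation.

Let $x$ be a point over $e_0\in\B^n$. The intersection of the $n$ hyperplanes through $x$ is convex and lies in a fiber of $p$, so it is $\{x\}$. Thus $g$ fixes $x$, and in the same way it fixes every point of $\Gamma_nx$. By Lemma~\ref{lem:twists}, $g$ lies in $Z_x$, and if $g\ne1$ its fixed set lies in a hyperplane. This is impossible, since no mirror contains an orbit of the lattice $\Lambda_n$. \qed

\begin{prop}\label{prop:three}
Every automorphism of $\calN_3$ is induced by an element of $\Gamma_3$.
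\end{prop}

\head{Proof:}
An essential simple closed curve on the six-times-punctured sphere bounds a disk with two punctures or a disk with three. Call it a {\em $2$-curve} or a {\em $3$-curve} accordingly. Half-twists commute exactly when their $2$-curves are disjoint. So by Theorem~\ref{thm:quoted}(3) and Lemma~\ref{lem:twists}, $\calN_3$ is the full subgraph of the curve graph on the $2$-curves.

For a three-times-punctured disk $Y$, let $S(Y)$ be the infinite set of $2$-curves in $Y$. Two intersecting $2$-curves fill a subsurface with at least four ends. They have infinitely many common neighbors exactly when some complementary disk $Y$ of that subsurface has at least three punctures. In that case $Y$ has exactly three, the subsurface is the opposite disk $Y^c$, and the set of common neighbors is $S(Y)$. Every $S(Y)$ arises in this way, and $S(Y^c)$ is the set of common neighbors of $S(Y)$.

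An automorphism of $\calN_3$ therefore permutes the pairs $\{Y,Y^c\}$, that is, the $3$-curves. A $2$-curve is disjoint from $\partial Y$ exactly when it lies in $S(Y)\cup S(Y^c)$, and distinct $3$-curves always intersect. So the automorphism extends to the curve graph. By Korkmaz's theorem \cite{Ko}, every automorphism of this curve graph is induced by a homeomorphism of the punctured sphere. Hence $G_3$ has index at most two in $\Aut(\calN_3)$, and Lemma~\ref{lem:faithful} shows that $\Aut(\calN_3)=\Gamma_3$. \qed

\head{Proof:} {\em (of Theorem~\ref{thm:graph}).}
Injectivity is Lemma~\ref{lem:faithful}. By Lemmas~\ref{lem:tube}(3), \ref{lem:link} and~\ref{lem:faithful}, for $n=3,4$ the pointwise stabilizer of $\St(H)$ in $\Gamma_n$ is $\ip{t_H}$. Applying the case $n=3$ inside a hyperplane of $X$, we get the following.
\begin{itemize}
\item[$(*)$] An element of $\Gamma$ that fixes two adjacent vertices $H,H'$ and all of their common neighbors lies in $\ip{t_H,t_{H'}}$.
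\end{itemize}

Let $\alpha\in\Aut(\calN)$. By transitivity, Lemma~\ref{lem:tube}(3) and Proposition~\ref{prop:three}, $\alpha$ agrees on each star with some element of $\Gamma$. We claim that it also agrees with an element of $\Gamma$ on the ball of radius two about any vertex $H$.

We may assume that $\alpha$ fixes $\St(H)$ pointwise. Let $H'$ be a neighbor of $H$. An element of $\Gamma$ that agrees with $\alpha$ on $\St(H')$ lies in $\ip{t_H,t_{H'}}$ by $(*)$. As $t_{H'}$ fixes $\St(H')$ pointwise, there is an integer $m(H')$ such that
$$\alpha=t_H^{m(H')}\quad\text{on }\St(H').$$
Suppose $H'$ and $H''$ are adjacent neighbors of $H$. Their common neighbors form a copy of $\calN_2$ containing $H$. The graph $\calN_2$ is vertex-transitive, and it is not complete because the roots $e_1$ and $e_0+e_1+e_2$ are not orthogonal. So $H'$ and $H''$ have a common neighbor $J\notin\St(H)$. Then
$$t_H^{m(H')}J=\alpha(J)=t_H^{m(H'')}J,$$
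and Lemma~\ref{lem:twists}(3) gives $m(H')=m(H'')$. The link of $H$ is connected, so $m$ is constant. This proves the claim.

For each $H$, choose $g_H\in\Gamma$ that agrees with $\alpha$ on the ball of radius two about $H$. If $H$ and $H'$ are adjacent, then $g_H^{-1}g_{H'}$ fixes both of their stars pointwise, so it lies in $\ip{t_H}\cap\ip{t_{H'}}=1$. Since $\calN$ is connected, $g_H$ does not depend on $H$, and it induces $\alpha$. \qed

\section{The electric metric}\label{sec:electric}

Fix a finite symmetric generating set $S$ of $\Gamma$, with word length $|\cdot|$ and left-invariant metric $d_\Gamma$. Fix a hyperplane $H_0$ and put $t=t_{H_0}$. We enlarge the alphabet $S$ by adding all the powers $t^m$, which we call {\em twist letters}. Let $\|\cdot\|$ be the resulting word length, and let $d_e(g,h)=\|g^{-1}h\|$ be the {\em electric metric}. Since $t$ fixes a point of $X$, the orbit map $g\mapsto go$ is Lipschitz for $d_e$. Throughout, $C$ denotes a constant that may change from one occurrence to the next.

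\begin{lem}\label{lem:proper}
For each $R$ there is an $R'$ such that $d(go,ho)\le R$ implies $d_e(g,h)\le R'$.
\end{lem}

\head{Proof:}
Cover the closed $R$-ball about $p(o)$ by finitely many balls $W_i$ of the kind used to define local models. Choose a local model $V_i$ over each $W_i$, with center $x_i$, so that $V=\bigcup V_i$ contains $o$. Let
$$\Phi=\{g\in\Gamma\mid gV\cap V\ne\varnothing\}.$$
By the Lebesgue number lemma, a geodesic of length at most $R$ starting at $o$ splits into a bounded number of segments, each lying in a translate of $V$. So if $d(o,go)\le R$, then $g$ is a product of boundedly many elements of $\Phi$. It remains to bound $\|\cdot\|$ on $\Phi$.

The image of $\Phi$ in $\Lambda$ is finite. Fix $\lambda$ in this image, indices $i,j$, and a point $y$ of the connected set $(W_i\cap\lambda W_j)-\calA$. If $g$ lifts $\lambda$ and $V_i\cap gV_j$ is nonempty, then path lifting shows that $V_i\cap gV_j$ contains a point over $y$. The deck transformations in $Z_{x_i}$ are transitive on the points of $V_i$ over $y$, and likewise for $V_j$ and $\lambda^{-1}y$. So all such $g$ lie in one double coset $Z_{x_i}g_0Z_{x_j}$. Each $Z_x$ is a product of at most four conjugates of $\ip t$, so $\|\cdot\|$ is bounded on this double coset. \qed

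\head{Counting.}
Balls in the electric metric are infinite, but we will see that they contain few elements of given word length. We bound the exponent of a twist letter by finding a short path between its endpoints that avoids its hyperplane. Brock and Farb \cite[\S5]{BF} bound subsurface projections in this way to verify bounded penetration in the pants graph. The next lemma takes the place of the Lipschitz property of those projections.

\begin{lem}\label{lem:winding}
For each $\epsilon>0$ there is a $C$ with the following property. Let $\sigma$ be a path from $ho$ to $ht^mo$ of length at most $L$, where $L\ge2$. Suppose $\sigma$ stays at least $\epsilon$ from $hH_0$ and within $K$ of $\Gamma o$. Then $|m|\le e^KL^C$.
\end{lem}

\head{Proof:}
We may take $h=1$. Write $H=H_0$ and $M=p(H)$, and let $\pi\colon X\to H$ be the nearest point projection. For $z\in\sigma$, the geodesic $[o,z]$ passes within a bounded distance of $\pi(z)$, because $H$ is convex and $d(o,H)$ is fixed. This geodesic lies within $\delta\log_2L+1$ of $\sigma$, by \cite[III.H.1.6]{BH}. Hence
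$$d(\pi(z),\Gamma o)\le K+C\log L.$$
By Lemma~\ref{lem:width} there is a $\rho$ with $e^{-K}L^{-C}\le\rho\le\epsilon$ such that $\eta(p\pi(z))>2\rho$ for every $z\in\sigma$. Since $\eta$ and $\pi_M$ are $1$-Lipschitz, the closed $\rho$-ball about each $\pi(z)$ lies in $U_H$.

Project $\sigma$ to the closed $\rho$-neighborhood of $H$. This neighborhood is convex, so the projection is $1$-Lipschitz, and it commutes with $t$. It sends $z$ to the point of $[\pi(z),z]$ at distance $\rho$ from $\pi(z)$. We obtain a path in $U_H$ of length at most $L$, at constant distance $\rho$ from $H$, that joins some point $o'$ to $t^mo'$. Along it $\theta_H$ changes by $m\pi/3$. By Lemma~\ref{lem:tube}(2) and \eqref{eq:angle},
$$|m|\pi/3\le L(1+\coth\rho),$$
and the lemma follows. \qed

To apply this we turn words into paths. For $s\in S$, fix a rectifiable path in $T$ from $o$ to $so$. Fix also a rectifiable path $c$ from $o$ to a point that lies on $H_0$ and on no other hyperplane, with $c$ contained in $T$ except for its endpoint. We represent $t^m$ by $c$ followed by the reverse of $t^mc$.

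A word $s_1\cdots s_k$, read from an element $u\in\Gamma$, now gives a path from $uo$ to $us_1\cdots s_ko$. If $s_i$ is a twist letter, we call $us_1\cdots s_{i-1}H_0$ its {\em hyperplane}. The path has length at most $Ck$ and stays within $C$ of $\Gamma o$. By compactness and the local models, there is a fixed $\epsilon>0$ such that the path stays at least $\epsilon$ from every hyperplane other than those of its twist letters.

In a shortest word, {\em distinct twist letters have distinct hyperplanes}. For if the outer letters of a subword $t^mwt^{m'}$ have the same hyperplane, then $w$ stabilizes $H_0$. The subword then equals $t^{m\pm m'}w$, which is shorter.

\begin{prop}\label{prop:count}
There is a $C$ such that, for all $N\ge2$ and $k\ge1$,
$$\#\{g\in\Gamma\mid |g|\le N,\ \|g\|\le k\}\le N^{Ck}.$$
\end{prop}

\head{Proof:}
Write such a $g$ as a shortest word in the enlarged alphabet. This word has at most $N$ letters, since $\|g\|\le|g|$. Close up its path using a word in $S$ of length $|g|$. Now remove the part of the loop that belongs to one twist letter $t^m$. What remains is a path of length at most $CN$ that stays $\epsilon$ away from the hyperplane of that letter. By Lemma~\ref{lem:winding}, $|m|\le N^C$. So $g$ is a word of length at most $k$ in an alphabet of at most $|S|+2N^C$ letters. \qed

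\head{Bottlenecks.}
The last estimate says that an electric path must come close to the thick points of the geodesic between its ends. The proof is the usual bisection argument; see \cite{Si} for its relatively hyperbolic form.

\begin{lem}\label{lem:bottleneck}
For each $K$ there is a $C$ with the following property. Let $g_0,\dots,g_N\in\Gamma$, where $N\ge2$ and $d_e(g_i,g_{i+1})\le1$ for each $i$. If $q\in\Gamma$ and $qo$ lies within $K$ of $[g_0o,g_No]$, then $d_e(q,g_i)\le C\log N$ for some $i$.
\end{lem}

\head{Proof:}
By (H1), the segment $[g_0o,g_No]$ contains a thick point $z_0$ within $2K+2\delta$ of $qo$. Let $j=\lfloor N/2\rfloor$. One of $[g_0o,g_jo]$ and $[g_jo,g_No]$ passes within $\delta$ of $z_0$, so by (H1) it contains a thick point $z_1$ within $4\delta$ of $z_0$. Repeat with that segment. After at most $\lceil\log_2N\rceil$ steps we reach a thick point on some $[g_io,g_{i+1}o]$, a segment of bounded length. Replace each thick point by a point of $\Gamma o$ within $C_0$ of it, and apply Lemma~\ref{lem:proper} to consecutive points. \qed

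\section{Products and cusps}\label{sec:products}

We now prove Theorem~\ref{thm:products}. Two points of $A_1\times A_2$ are joined by many nearly disjoint paths, too many to pass through one bottleneck. So the geodesic between their images can make electric progress only inside a cusp. We show that it is always the same cusp, and then remove the electrification.

\head{Proof:} {\em (of Theorem~\ref{thm:products}).}
Give $A=A_1\times A_2$ the sum of the word metrics. Choose $\mu>1$ so that for every integer $r\ge0$ the $r$-balls in $A_1$ and $A_2$ have at least $\mu^r$ elements. Let $K=\max\{C_0,K_0+2\delta\}$. All constants below depend only on $\kappa$, $\mu$ and the fixed data of $\Gamma$.

\head{Step 1.} {\em There is a $C_1\ge1$ such that the following holds for all large $R$, with $D=C_1\log^2R$. If $d(a,b)\le R$ and $qo$ lies within $K$ of $[f(a)o,f(b)o]$, then $q$ lies within electric distance $D$ of $f(a)$ or of $f(b)$.}

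\medskip
Write $a=(a_1,a_2)$ and $b=(b_1,b_2)$, and let $r\le R$ be a positive integer. Choose at least $\mu^r$ pairs $(u,v)\in A_1\times A_2$ with $|u|,|v|\le r$, so that no two pairs have the same $u$ or the same $v$. For each pair, join $a$ to $b$ by geodesics through the points
$$a,\quad(a_1u,a_2v),\quad(b_1u,a_2v),\quad(b_1u,b_2v),\quad b.$$
This path has length at most $9R$, and its first and last legs have length at most $2r$. The two middle legs lie in $A_1\times\{a_2v\}$ and in $\{b_1u\}\times A_2$. So each point of $A$ lies on the middle legs of at most two of the paths.

The image of each path can be filled in to a path of length at most $9\kappa R$ in the Cayley graph of $\Gamma$. By Lemma~\ref{lem:bottleneck}, each path contains a point $x$ with $d_e(f(x),q)\le C_2\log R$. Suppose $q$ is at electric distance more than $2\kappa r+C_2\log R$ from both $f(a)$ and $f(b)$. Then each such $x$ lies on a middle leg. We obtain at least $\mu^r/(2\kappa)$ distinct elements $f(x)$, forming a set of electric diameter at most $2C_2\log R$ and word diameter at most $18\kappa R$. By Proposition~\ref{prop:count},
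$$\mu^r\le2\kappa\,e^{C\log^2R}.$$
This fails for $r=\lceil C_3\log^2R\rceil$ with $C_3$ large enough, and this $r$ is at most $R$ when $R$ is large. Step 1 follows.

\head{Step 2.} {\em If $R$ is large, then for each $a\in A$ there are a point $b$ and a cusp $O(a)$ such that $d(a,b)\le R/4$ and $d_e(f(a),f(b))\ge10D$, and such that $f(a)$ and $f(b)$ lie within electric distance $2D$ of $P_{O(a)}$.}

\medskip
The image of the $R/4$-ball about $a$ has at least $\mu^{\lfloor R/4\rfloor}/\kappa$ elements. By Proposition~\ref{prop:count}, at most $e^{C\log^3R}$ of them lie within electric distance $10D$ of $f(a)$. So a point $b$ with the first two properties exists.

The thick points of $[f(a)o,f(b)o]$ form a compact set $Y$ containing both endpoints. For $z\in Y$ choose $q(z)\in\Gamma$ with $d(q(z)o,z)\le C_0$, taking $f(a)$ and $f(b)$ at the endpoints. By Step 1 we have $Y=Y_a\cup Y_b$, where $q(z)$ is within electric distance $D$ of $f(a)$ for $z\in Y_a$, and of $f(b)$ for $z\in Y_b$. If $z\in Y_a$ and $z'\in Y_b$, then $d_e(q(z),q(z'))\ge8D$. For large $R$, Lemma~\ref{lem:proper} then gives $d(z,z')>1$.

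Some complementary interval of $Y$ therefore has one end in $Y_a$ and the other in $Y_b$. This interval lies in a single cusp $O(a)$, and its ends lie on $\partial O(a)$. By Lemmas~\ref{lem:cusp}(2) and~\ref{lem:proper}, $f(a)$ and $f(b)$ are within electric distance $D+C\le2D$ of $P_{O(a)}$.

\head{Step 3.} {\em If $R$ is large, then $O(a)$ does not depend on $a$.}

\medskip
Suppose that $d(a,a')=1$ and that $O=O(a)$ differs from $O'=O(a')$. Let $b$ and $b'$ be the points given by Step 2, and let $q$ be the element given by Lemma~\ref{lem:pairs}(3). Since $d_e(f(a),f(b))\ge10D$, there is an $x\in\{a,b\}$ with $d_e(f(x),q)\ge5D$. Choose $x'\in\{a',b'\}$ in the same way. Then $d(x,x')\le R$.

Take $u\in P_O$ and $u'\in P_{O'}$ within electric distance $2D$ of $f(x)$ and $f(x')$ respectively. The point $qo$ lies within $K_0$ of $[uo,u'o]$, and hence within $K$ of one of the segments
$$[uo,f(x)o],\qquad[f(x)o,f(x')o],\qquad[f(x')o,u'o].$$
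For the middle segment, Step 1 puts $q$ within electric distance $D$ of $f(x)$ or $f(x')$. For the other two, Lemma~\ref{lem:bottleneck} puts it within $2D+C\log D\le3D$. Each case contradicts the choice of $x$ and $x'$, and Step 3 follows.

\medskip
Now fix $R$, and with it $D$. After a left translation we may assume that $O(a)=O_0$ for all $a$. Then $f(A)$ lies within electric distance $2D$ of $P$.

\head{Step 4.} {\em The set $f(A)$ lies within bounded word distance of $P$.}

\medskip
For each $a\in A$ write $f(a)=u_aw_a$, where $u_a\in P$ and $w_a$ is a word in the enlarged alphabet, chosen as short as possible. It has at most $2D$ letters, so it suffices to bound the exponents of its twist letters. We read $w_a$ from $u_a$.

The hyperplanes of the twist letters of $w_a$ are distinct. Moreover, none of them meets $O_0$. Indeed, if the hyperplane $H$ of a letter $t^m$ met $O_0$, then $t_H$ would lie in $P$. We could then delete the letter and replace $u_a$ by $t_H^{\pm m}u_a$.

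Suppose a hyperplane $H$ occurs in both $w_a$ and $w_{a'}$. Then $f(a)o$ and $f(a')o$ both lie within $CD$ of $H$ and of $O_0$. By (H2) they are a bounded distance apart. So by Lemma~\ref{lem:proper} we have $d_e(f(a),f(a'))\le E$ for a constant $E\ge1$. On the other hand, by Proposition~\ref{prop:count} the number of $a'$ with $d(a,a')\le r$ and $d_e(f(a),f(a'))\le E$ is bounded by a polynomial in $r$. Hence there is a constant $r$ such that the $r$-ball about any $a$ contains a point $a'$ for which $w_a$ and $w_{a'}$ have no hyperplane in common.

Fix a point $o_1\in T$ with $b_{O_0}(o_1)\le-1$, and a rectifiable path in $T$ from $o$ to $o_1$. Given $a$, choose $a'$ as above, and form a loop from the following pieces:
\begin{itemize}
\item the path of $w_a$, from $u_ao$ to $f(a)o$;
\item the path of a word in $S$ of length at most $\kappa r$, from $f(a)o$ to $f(a')o$;
\item the reverse of the path of $w_{a'}$;
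\item the geodesic $[u_{a'}o_1,u_ao_1]$, joined to $u_{a'}o$ and $u_ao$ by translates of the fixed path.
\end{itemize}
The first three pieces have bounded length, and therefore so does the fourth. We have $b_{O_0}\le-1$ along the geodesic, so it stays at least $1$ from every hyperplane that misses $O_0$. Thus, if we remove the part of the loop that belongs to a twist letter $t^m$ of $w_a$, we are left with a path of bounded length that stays a definite distance from the hyperplane of that letter. Lemma~\ref{lem:winding} bounds $|m|$, and the theorem follows. \qed

\section{Quasi-isometries and commensurations}\label{sec:qi}

For subsets of $\Gamma$, we write $Y\approx Y'$ if they lie at finite Hausdorff distance in the word metric, and $N_r(Y)$ for the $r$-neighborhood. We use a standard fact \cite[Lem.~2.2]{MSW}: for subgroups $Q$ and $Q'$ and any $r\ge0$,
\begin{equation}\label{eq:coarse}
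N_r(Q)\cap N_r(Q')\approx Q\cap Q'.
\end{equation}
In particular, $Q$ lies in a bounded neighborhood of $Q'$ exactly when $Q\cap Q'$ has finite index in $Q$.

\head{Proof:} {\em (of Theorem~\ref{thm:main}).}
Let $\phi$ be a $(K,K)$-quasi-isometry of $\Gamma$.

\head{The action on cusps.}
By Lemma~\ref{lem:cusp}(3), $P$ has a finite-index subgroup $A$ that is a product of two groups of exponential growth. For $g\in\Gamma$, the map $a\mapsto\phi(ga)$ on $A$ satisfies the hypotheses of Theorem~\ref{thm:products}, with $\kappa$ depending only on $K$. So $\phi$ carries each coset $P_O$ into a uniformly bounded neighborhood of some coset $P_{O'}$. The same holds for a quasi-inverse of $\phi$.

The set $P_O\,o$ is unbounded in $X$. By (H2), no coset of $P$ lies in a bounded neighborhood of a different one. It follows that there is a permutation $\phi_*$ of the cusps such that
\begin{equation}\label{eq:cosets}
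d_{\rm Haus}(\phi(P_O),P_{\phi_*O})\le D_1
\end{equation}
for all $O$, where $D_1$ depends only on $K$. Since $P_O\approx\Gamma_O$, we conclude from \eqref{eq:coarse} that
\begin{equation}\label{eq:intersections}
\phi(\Gamma_O\cap\Gamma_{O'})\approx\Gamma_{\phi_*O}\cap\Gamma_{\phi_*O'}.
\end{equation}

\head{The action on hyperplanes.}
Let $H$ be a hyperplane. By Lemma~\ref{lem:pairs}, there are cusps $O\ne O'$ with $\Gamma_O\cap\Gamma_{O'}\approx\ip{t_H}$. By \eqref{eq:intersections} and the same lemma, $\phi(\ip{t_H})$ is at finite Hausdorff distance from a group $\Z^j$ generated by $j$ twists. Inclusions of finitely generated subgroups are coarse embeddings, so $\Z^j$ is coarsely equivalent to $\Z$, and $j=1$. Thus
$$\phi(\ip{t_H})\approx\ip{t_{\phi_*H}}$$
for some hyperplane $\phi_*H$. It is unique, because by Lemma~\ref{lem:twists}(2) distinct twists have no common nontrivial power. A quasi-inverse of $\phi$ induces the inverse map, so $\phi_*$ permutes the hyperplanes.

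By Lemmas~\ref{lem:pairs} and~\ref{lem:twists}(2), two hyperplanes $H$ and $H'$ meet if and only if there are cusps $O\ne O'$ such that $\ip{t_H}$ and $\ip{t_{H'}}$ both lie in a bounded neighborhood of $\Gamma_O\cap\Gamma_{O'}$. By \eqref{eq:intersections}, this condition is preserved by $\phi$ and by its quasi-inverse. So $\phi_*$ is an automorphism of $\calN$.

By Theorem~\ref{thm:graph}, this automorphism is induced by a unique $g\in\Gamma$. Left multiplication by any $h\in\Gamma$ induces the usual action of $h$ on $\calN$, and maps at bounded distance induce the same automorphism. This proves the uniqueness asserted in the theorem. Composing with left multiplication by $g^{-1}$, we may now assume that $\phi_*$ fixes every hyperplane.

\head{Bounded displacement.}
We first check that $\phi_*$ fixes every cusp. Suppose that $O'=\phi_*O$ differs from $O$. If $H$ meets $O$, then $t_H\in\Gamma_O$. Hence $\ip{t_H}\approx\phi(\ip{t_H})$ lies in a bounded neighborhood of $\Gamma_{O'}$. So a nontrivial power of $t_H$ lies in $\Gamma_O\cap\Gamma_{O'}$, and $H$ contains $\ell(O,O')$. But infinitely many hyperplanes meet $O$, while at most four pass through any point. This is a contradiction.

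By Lemma~\ref{lem:pairs} with $j=0$, there is an $h\in\Gamma$ such that $P\cap hPh^{-1}$ is finite. Each $x\in\Gamma$ lies in $xP$ and within $|h|$ of $xhP$. By \eqref{eq:cosets}, there is a $D_2$ depending only on $K$ such that
$$x^{-1}\phi(x)\in N_{D_2}(P)\cap N_{D_2}(hP).$$
The right side is finite by \eqref{eq:coarse}, and it does not depend on $x$. So $d_\Gamma(x,\phi(x))$ is bounded in terms of $K$. This proves the first statement of the theorem.

\medskip
The second statement follows in the usual way (see \cite{Sc}). Let $Q$ be a finitely generated group quasi-isometric to $G$, and hence to $\Gamma$. Transporting the left action of $Q$ on itself gives a proper, cobounded quasi-action of $Q$ on $\Gamma$ with uniform constants. Each $q\in Q$ acts at uniformly bounded distance from left multiplication by a unique element $\tau(q)\in\Gamma$. By uniqueness, $\tau$ is a homomorphism. Its kernel is finite because the quasi-action is proper, and its image has finite index because the quasi-action is cobounded. \qed

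\head{Proof:} {\em (of Theorem~\ref{thm:comm}).}
An isomorphism $\iota\colon Q\to Q'$ between finite-index subgroups of $G$ extends to a quasi-isometry of $\Gamma$. So it lies at bounded distance from left multiplication by some $g\in\Gamma$. For $h\in Q$, the identity $\iota(hx)=\iota(h)\iota(x)$ shows that left multiplication by $gh$ and by $\iota(h)g$ are a bounded distance apart. Hence $\iota(h)=ghg^{-1}$.

If an element of $\Gamma$ centralizes $Q$, then left multiplication by it has bounded displacement, so it is trivial. Thus $g$ is unique. Finally, $G$ is normal of index two in $\Gamma$, so every element of $\Gamma$ induces an automorphism of $G$, and $\Out(G)=\Gamma/G$. \qed

\section{Questions}

Three problems are left open by our methods.

\begin{quest}
Is every coarse embedding of $\Gamma$ in itself at bounded distance from a left translation?
\end{quest}
Theorem~\ref{thm:products} applies to such a map, but we used a quasi-inverse to see that distinct cusps go to distinct cusps.

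\begin{quest}
Is $G$ the full group of biholomorphisms of the universal cover of $\calM$?
\end{quest}
This would be the analogue of Royden's theorem. For biholomorphisms that normalize $G$, it is proved in \cite{BFJS}.

\begin{quest}
For which orthogonal arrangements in compact ball quotients is the fundamental group of the complement quasi-isometrically rigid?
\end{quest}
Such a quotient has no cusps, and its links need not be graphs of curves, so both halves of the proof would have to be replaced.

\end{document}
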